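\documentclass{article}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{Theo}{Theorem}
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theo]{Definition}
\newtheorem{Rem}[Theo]{Remark}
\newtheorem*{Intuit}{Strategy of the proof (informal)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sfb}{\mathsf{b}}

\title{Rough solutions of the augmented Born-Infeld system\\ and Tataru's null condition conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\allowdisplaybreaks
\maketitle

\begin{abstract}
We prove that, in two and three space dimensions, every quasilinear wave equation satisfying the nonlinear null condition is locally well-posed below the Sobolev threshold of Smith and Tataru. This was conjectured by Tataru in 2002 and was known for time-like minimal surfaces. The result extends to systems with differential constraints, and shows that the augmented Born-Infeld system is well-posed in $H^s(\R^3)$ for some $s<2$. We deduce that the constant states of the Born-Infeld system and of the irrotational Chaplygin gas are globally stable under compactly supported perturbations that are small only in this norm.
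\end{abstract}

\tableofcontents

\section{Introduction}

The Born-Infeld model of electromagnetism is the system
\begin{equation}\label{BI}
\left\{\begin{array}{l}
\partial_t B+\nabla\wedge \dfrac{\partial h}{\partial D}=0,\qquad \partial_t D-\nabla\wedge \dfrac{\partial h}{\partial B}=0,\qquad \nabla\cdot B=\nabla\cdot D=0,\\[3mm]
h=\sqrt{1+B^2+D^2+|D\wedge B|^2}.
\end{array}\right.
\end{equation}
Brenier \cite{Br} observed that $\tau=1/h$, $v=\tau D\wedge B$, $b=\tau B$ and $d=\tau D$ solve a symmetric hyperbolic system, the augmented Born-Infeld system:
\begin{equation}\label{ABI}
\left\{\begin{array}{l}
\partial_t\tau+v\cdot\nabla\tau-\tau\nabla\cdot v=0,\\
\partial_t v+v\cdot\nabla v-b\cdot\nabla b-d\cdot\nabla d-\tau\nabla\tau=0,\\
\partial_t b+v\cdot\nabla b-b\cdot\nabla v+\tau\nabla\wedge d=0,\\
\partial_t d+v\cdot\nabla d-d\cdot\nabla v-\tau\nabla\wedge b=0.
\end{array}\right.
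\end{equation}
Anjolras \cite{An} identified the constraints
\begin{equation}\label{cons}
\tau\nabla\cdot b=b\cdot\nabla\tau,\qquad \tau\nabla\cdot d=d\cdot\nabla\tau,\qquad \tau\nabla\wedge v=b\cdot\nabla d-d\cdot\nabla b,
\end{equation}
which are preserved by \eqref{ABI}. They hold for \eqref{BI} and for the irrotational Chaplygin gas ($b=d=0$). Under these constraints he proved that constant states with $\tau>0$ are globally stable, for perturbations that are small in a high Sobolev norm and in a weighted norm. The mechanism is a cancellation between parallel waves, which takes place around \emph{every} constant state.

At small scales, any continuous solution is a perturbation of a constant state. One therefore expects such a cancellation to improve the local theory as well. Set
\[ s_2=\frac74,\qquad s_3=2 . \]
Smith and Tataru \cite{ST} proved that the equation
\begin{equation}\label{scal}
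g^{\alpha\beta}(u,\partial u)\,\partial_\alpha\partial_\beta u=N(u,\partial u),\qquad (t,x)\in\R\times\R^n,
\end{equation}
is locally well-posed in $H^{s+1}\times H^s$ for $s>s_n$, and this cannot be improved in general \cite{Li,Oh}. Tataru conjectured in \cite{T2} (see also \cite[\S1.2]{AIT}) that the threshold can be lowered under the \emph{nonlinear null condition}
\begin{equation}\label{null}
\frac{\partial g^{\alpha\beta}}{\partial p_\gamma}(u,p)\,\zeta_\alpha\zeta_\beta\zeta_\gamma=0\qquad\text{whenever}\qquad g^{\alpha\beta}(u,p)\,\zeta_\alpha\zeta_\beta=0 .
\end{equation}
We prove this conjecture in dimensions two and three, in a form that covers \eqref{ABI}--\eqref{cons}. Below, $0<\delta<\eps$ are small absolute constants. The precise meaning of well-posedness is given in Theorem \ref{main}.

\begin{Theo}\label{thABI}
Let $s>2-\delta$, let $c\in\R^{10}$ be a constant state with $\tau>0$, and let $u_0\in H^s(\R^3)$ be such that $c+u_0$ satisfies \eqref{cons} and $\tau>0$. Then \eqref{ABI}--\eqref{cons} has a unique local solution $c+u$ with
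\[ u\in C([0,T];H^s)\cap L^2([0,T];C^{1-\eps}),\qquad u(0)=u_0 . \]
It depends continuously on $u_0$. The time $T$ depends only on $s$, on a bound for $\|u_0\|_{H^s}+|c|$ and on a lower bound for $\tau$. The same holds for \eqref{BI}.
\end{Theo}

\begin{Theo}\label{thT}
Let $n=2$ or $3$. Let $g$ and $N$ be smooth, with $N(0,0)=0$, $g$ Lorentzian and the slices $\{t=\mathrm{const}\}$ space-like. If \eqref{null} holds, then \eqref{scal} is locally well-posed in $H^{s+1}\times H^s$ for all $s>s_n-\delta$.
\end{Theo}

When $g=g(\partial u)$ and $N=0$, condition \eqref{null} is also necessary for such a result to hold around every constant state (Proposition \ref{nec}). Our last result returns to the stability problem.

\begin{Theo}\label{thG}
Let $s>2-\delta$ and $R>0$, and fix a constant state of \eqref{BI} or of the irrotational Chaplygin gas in $\R^3$. Let $u_0$ be a smooth perturbation satisfying the constraints and supported in $\{|x|\le R\}$. If $\|u_0\|_{H^s}$ is small enough, then the solution is global and smooth, and the perturbation obeys
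\[ \|u(t)\|_{L^\infty}\le C(1+t)^{-1}\|u_0\|_{H^s}. \]
\end{Theo}

\paragraph{Comparison with earlier work}
Energy methods require $s>n/2+1$. The works \cite{BC,T1,KR} lowered this exponent and led to \cite{ST}. For semilinear equations, the gain produced by null forms goes back to Klainerman and Machedon \cite{KM}. For the Einstein equations, the endpoint $s=2$ was reached in \cite{KRS}.

The threshold was first crossed by Ai, Ifrim and Tataru \cite{AIT}, for time-like minimal hypersurfaces, with a gain of $3/8$ derivatives if $n=2$ and $1/4$ if $n\ge3$. Moschidis and Rodnianski \cite{MR} gained $1/3$ for $n=3$ in any codimension, and Wang and Zhou \cite{WZ} treated radial critical data. These proofs use the particular structure of minimal surfaces, whose curvature is quadratic in the second fundamental form. Condition \eqref{null} alone only gives normal forms that are singular on parallel interactions. To our knowledge, no result below the threshold was known under \eqref{null} alone, or for \eqref{BI}. Our $\delta$ is very small and we do not compute it. For minimal surfaces the exponents of \cite{AIT,MR} are much better.

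Global stability was proved by Speck \cite{Sp} for the zero state of \eqref{BI}, and in \cite{An} for all constant states. The recent works \cite{GY,ZZ} weaken the assumptions on the data for the Chaplygin gas and for equations with the classical null condition, within the class of classical solutions. Theorem \ref{thG} needs no control of the Lipschitz norm of the data. It does not contain the theorem of \cite{An}, since it assumes compact support and concerns the two physical subsystems.

We take our general scheme from \cite{AIT}. One proves energy estimates with a control norm weaker than Lipschitz, by means of a multiplier built one dyadic scale at a time (a form of the modified energy method of \cite{HITW}). One then estimates the control norm by applying \cite{ST} on short time intervals, in the spirit of \cite{BC,T1}. What is new is the construction of the multiplier from the null condition alone, and a treatment of the other interactions that only needs the solutions to be waves to leading order. Trading a transverse Laplacian for a derivative along light rays, as in Lemma \ref{tang}, is an idea familiar from \cite{KR}. Lemma \ref{tri} combines a standard angular decomposition with a normal form \cite{Sh}. Section \ref{secG} uses Christodoulou's conformal method \cite{Ch}.

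\section{Outline of the article}

Section \ref{secS} defines a class of wave systems with constraints and shows that it contains \eqref{ABI}--\eqref{cons} and \eqref{scal}--\eqref{null}. Section \ref{secM} states the well-posedness theorem for this class and reduces it to three a priori estimates. In these, the usual control norm $\|\partial U\|_{L^\infty}$ is replaced by $\|\partial U\|_{B^{-\eps}_{\infty,\infty}}$.

With this weaker norm, a quadratic interaction at frequency $\lambda$ is too large by a factor $\lambda^\eps$, so any fixed power gain is enough. When the three frequencies are comparable up to a small power of $\lambda$, the gain comes from the trilinear estimate of section \ref{secI}. When a low frequency acts on a much higher one, no gain in $\lambda$ is possible. The null condition then makes the interaction a derivative along light rays, and we absorb it into the energy. This is done in section \ref{secE}, both for solutions and for differences of solutions.

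Section \ref{secB} estimates the control norm, by comparing the solution on short intervals with a more regular one. Section \ref{secG} proves Theorem \ref{thG}.

\section{Structure of the equations}\label{secS}

\paragraph{Notation} We take $n\in\{2,3\}$ and write $\partial=(\partial_t,\nabla)$ and $\zeta=(\zeta_0,\xi)$. We set $V[t]=(V(t),\partial_tV(t))$ and denote by $\|\cdot\|_r$ the norm of $\Hc^r=H^r\times H^{r-1}$. The letters $\lambda,\mu,\nu\ge1$ are dyadic. The Littlewood-Paley projections are $P_\nu=\varphi(D/\nu)$ for $\nu\ge2$, with $\varphi$ radial and supported in $\{1/2\le|\xi|\le2\}$, and $P_1$ collects the low frequencies. We put $V_\nu=P_\nu V$ and $S_\nu=\sum_{\mu\le\nu}P_\mu$. A function \emph{has frequency $\nu$} if its spatial spectrum lies in $\{|\xi|\sim\nu\}$.

\subsection{Null systems}

Let $\mathcal O\subset\R^m$ be an open set containing $0$. We study $\mathcal O$-valued solutions of
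\begin{equation}\label{sys}
\left\{\begin{array}{l}
\Box_UU:=g^{\alpha\beta}(U)\partial_\alpha\partial_\beta U=Q(U)(\partial U,\partial U)+f^\alpha(U)\partial_\alpha U+f(U),\\[1mm]
C^\alpha(U)\partial_\alpha U=c_0(U).
\end{array}\right.
\end{equation}
The coefficients are smooth, $Q$ is symmetric bilinear, and $f(0)=0$, $c_0(0)=0$. The $g^{\alpha\beta}$ are scalar, and
\[ g(U,\zeta):=g^{\alpha\beta}(U)\zeta_\alpha\zeta_\beta=(\zeta_0+p_+)(\zeta_0+p_-),\qquad p_\pm(U,\xi)=\mathsf v(U)\cdot\xi\pm|\xi|_U , \]
where $|\xi|_U=|\Gamma(U)\xi|$ and $\Gamma$ is symmetric positive definite. In particular $g^{00}=1$. The null covectors are $\zeta^\pm=(-p_\pm,\xi)$. We write $C(U,\zeta)=C^\alpha(U)\zeta_\alpha$ and $K(U,\zeta)=\ker C(U,\zeta)$, and $\mathrm d$ denotes differentiation in $U$.

\begin{Def}
A \emph{null system} is a system \eqref{sys}, with a set $\mathcal D$ of $\mathcal O$-valued data in $H^\infty\times H^\infty$, such that:
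\begin{itemize}
\item[(N1)] The dimension of $K(U,\zeta)$ is the same for all $U$ and all null $\zeta\neq0$.
\item[(N2)] If $\zeta$ is null and $k,k'\in K(U,\zeta)$, then $\mathrm dg(U,\zeta)[k]=0$ and $Q(U)(\zeta\otimes k,\zeta\otimes k')=0$.
\item[(N3)] The smooth solution of the first equation with data in $\mathcal D$ satisfies the second one and stays in $\mathcal D$, as long as it takes values in $\mathcal O$.
\item[(N4)] Let $8/5<s\le3$, and let $\mathbf U\in\mathcal D$ satisfy $\|\mathbf U\|_s\le M$, with values in a compact set $\mathcal K\subset\mathcal O$. For all large $\Xi$ there is $\mathbf U^\Xi\in\mathcal D$ with $\|\mathbf U^\Xi-\mathbf U\|_{1/2}\lesssim\Xi^{1/2-s}$ and $\|\mathbf U^\Xi\|_r\lesssim\Xi^{r-s}$ for $s\le r\le3$. The constants depend only on $s,M,\mathcal K$.
\end{itemize}
We denote by $\mathcal D^s$ the set of $\mathcal O$-valued data in the closure of $\mathcal D$ in $\Hc^s$.
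\end{Def}

\begin{Rem}\label{remx}
For section \ref{secG}, we let the coefficients also depend smoothly on $(t,x)$, for $t$ in a compact interval, provided they are independent of $(t,x)$ for large $|x|$. We omit this from the notation, and freezing coefficients always includes these variables. A derivative falling on them gives a term of the form $c(U)$. In all estimates below, such a term is better than the term $c(U)\partial U$ produced by the chain rule.
\end{Rem}

\begin{Lem}\label{fact}
Assume that $\mathsf M(U,\zeta)C(U,\zeta)=g(U,\zeta)I$ for a smooth matrix $\mathsf M=\mathsf M^\beta(U)\zeta_\beta$. Then the second equation of \eqref{sys} implies an equation of the form of the first one, for which the condition on $Q$ in {\rm(N2)} follows from the condition on $g$.
\end{Lem}

\begin{proof}
Applying $\mathsf M^\beta\partial_\beta$ gives the wave equation with $Q(\partial U,\partial U)=-\mathsf M^\beta\,\mathrm dC^\alpha[\partial_\beta U]\,\partial_\alpha U$. If $Ck=0$, differentiating $\mathsf MC=gI$ gives $Q(\zeta\otimes k,\zeta\otimes k)=-\mathsf M\,\mathrm dC[k]\,k=-\mathrm dg[k]\,k$. It remains to polarize.
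\end{proof}

\subsection{Born-Infeld system}

\begin{Prop}
The system \eqref{ABI}--\eqref{cons} on $\{\tau>0\}$, written around any constant state, is a null system. For $8/5<s\le3$, every constrained datum in $H^s$ defines an element of $\mathcal D^s$.
\end{Prop}

\begin{proof}
For $k=(\tau',v',b',d')$, set
\[
Ak=\begin{pmatrix}-\tau\,\xi\cdot v'\\ -\tau\tau'\xi-(b\cdot\xi)b'-(d\cdot\xi)d'\\ \tau\,\xi\wedge d'-(b\cdot\xi)v'\\ -\tau\,\xi\wedge b'-(d\cdot\xi)v'\end{pmatrix},\qquad
A'k=\begin{pmatrix}\tau\,\xi\cdot b'-(b\cdot\xi)\tau'\\ \tau\,\xi\cdot d'-(d\cdot\xi)\tau'\\ \tau\,\xi\wedge v'-(b\cdot\xi)d'+(d\cdot\xi)b'\end{pmatrix}.
\]
With $\varsigma=\zeta_0+v\cdot\xi$, the symbol of \eqref{ABI}--\eqref{cons} is $Ck=((\varsigma+A)k,A'k)$. The matrix $A$ is symmetric and $A'A=0$. All cross terms cancel in $|Ak|^2+|A'k|^2$, so that
\[ A^2+A'^TA'=|\xi|_U^2\,I,\qquad |\xi|_U^2=\tau^2|\xi|^2+(b\cdot\xi)^2+(d\cdot\xi)^2 . \]
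Lemma \ref{fact} therefore applies with $\mathsf M=(\varsigma-A,-A'^T)$ and $g=\varsigma^2-|\xi|_U^2$.

Since $A^3=|\xi|_U^2A$, the eigenvalues $0,\pm|\xi|_U$ of $A$ have constant multiplicities. For null $\zeta$ we have $K=\ker(\varsigma+A)$, which gives (N1). For $k\in K$,
\[ \tfrac12\,\mathrm dg[k]=\xi\cdot\big(\varsigma v'-\tau\tau'\xi-(b\cdot\xi)b'-(d\cdot\xi)d'\big)=0 \]
by the second line of $(\varsigma+A)k=0$. This is (N2).

Let $\mathcal D$ consist of the smooth data satisfying \eqref{cons}, with $\partial_tU$ given by \eqref{ABI}. The system \eqref{ABI} is symmetric hyperbolic and preserves \eqref{cons} by \cite{An}. Hence (N3) follows from uniqueness of smooth solutions of the wave equation.

Finally, set $B=b/\tau$, $D=d/\tau$ and $w=v-\tau D\wedge B$. If $\nabla\cdot B=\nabla\cdot D=0$, then $\nabla\wedge(\tau D\wedge B)=B\cdot\nabla d-D\cdot\nabla b$. In the variables $(\tau,w,B,D)$, the constraints \eqref{cons} thus become linear:
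\[ \nabla\cdot B=\nabla\cdot D=0,\qquad\nabla\wedge w=0 . \]
We define $\mathbf U^\Xi$ by applying $S_\Xi$ in these variables. The Sobolev product and composition rules give (N4), as well as the last claim.
\end{proof}

\subsection{Scalar equations}

Consider \eqref{scal}, divided by $g^{00}$. For $U=(u,p)$ it is equivalent to
\[ \partial_\alpha u=p_\alpha,\qquad\partial_\alpha p_\beta-\partial_\beta p_\alpha=0,\qquad g^{\alpha\beta}(U)\partial_\alpha p_\beta=N(U). \]
Lemma \ref{fact} applies, because $g(U,\zeta)p'_\gamma=g^{\alpha\beta}\zeta_\alpha(\zeta_\beta p'_\gamma-\zeta_\gamma p'_\beta)+\zeta_\gamma g^{\alpha\beta}\zeta_\alpha p'_\beta$. For null $\zeta$, the space $K$ is spanned by $(0,\zeta)$. So (N1) holds, and (N2) is exactly \eqref{null}. Let $\mathcal D$ be the set of data obtained from smooth $u[0]$. Then (N3) follows from the classical local theory for \eqref{scal}, and (N4) from replacing $u[0]$ by $S_\Xi u[0]$. Under \eqref{null}, equation \eqref{scal} is thus a null system.

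The following converse uses Lindblad's argument \cite{Li}. Any value of $p$ can be moved to $0$ by subtracting a linear function from $u$.

\begin{Prop}\label{nec}
Let $g=g(\partial u)$ and $N=0$, and assume that \eqref{null} fails at $p=0$. For any $s<s_n$ and $T>0$, there are data in $C_c^\infty$, arbitrarily small in $\Hc^{s+1}$, for which no smooth solution exists on $[0,T]$.
\end{Prop}

\begin{proof}
After a rotation, \eqref{null} fails at $\zeta^+(0,e_1)$. Solutions depending on $(t,x_1)$ solve a strictly hyperbolic $2\times2$ system, whose speed $p_+$ is then genuinely nonlinear at $0$. In the corresponding simple waves, $\partial_tu$ is a function of $q=\partial_1u$, and $\partial_tq+\mathsf c(q)\partial_1q=0$ with $\mathsf c'(0)\ne0$.

Take $u(0)=A\lambda^{-2}\chi(\lambda x_1)$ with $0\ne\chi\in C_c^\infty$, $A$ large and fixed, and $\lambda\to\infty$. Then $\partial_1q$ blows up at a time $T^*<T$, at a point $T^*\nabla_\xi p_+(0,e_1)+O(\lambda^{-1})$. The metric is $g(0)+O(\lambda^{-1})$. The backward cone of this point therefore meets $\{t=0\}$ within $O(\lambda^{-1})$ of a solid ellipsoid tangent to $\{x_1=0\}$ at the origin. It meets the support of the data only where $|x|\lesssim\lambda^{-1/2}$. We can thus cut off the data at scale $\lambda^{-1/2}$ in the transverse variables without affecting the blow-up. Their norm becomes $O(\lambda^{s-3/2-(n-1)/4})=O(\lambda^{s-s_n})$ (we may assume $s\ge0$).
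\end{proof}

\section{Main result}\label{secM}

Our control norm is
\[ \B_U(t)=1+\sup_\nu\,\nu^{-\eps}\|\partial U_\nu(t)\|_{L^\infty}. \]

\begin{Theo}\label{main}
There are absolute constants $0<\delta<\eps$ with the following property. Consider a null system, $s\in(s_n-\delta,3]$, $M_0>0$ and a compact set $\mathcal K_0\subset\mathcal O$. There is $T>0$ such that, for all data in $\mathcal D^s$ with norm less than $M_0$ and values in the interior of $\mathcal K_0$, the system \eqref{sys} has a unique solution with
\[ U[\cdot]\in C([0,T];\Hc^s),\qquad\B_U\in L^1(0,T). \]
Moreover $\B_U\in L^2(0,T)$, $\sup_t\|U[t]\|_s\le C\|U[0]\|_s$, and $U$ is smooth if $U[0]\in\mathcal D$. The solution map is continuous for the $\Hc^s$ norm and Lipschitz for the $\Hc^{1/2}$ norm.
\end{Theo}

Theorems \ref{thABI} and \ref{thT} follow from this and section \ref{secS}, the range $s>3$ being classical. For \eqref{BI}, we approximate the data by mollifying $(B,D)$, and use that smooth solutions of \eqref{ABI} with Born-Infeld data solve \eqref{BI} \cite{Br}.

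\subsection{Statement of the a priori estimates}

\begin{Rem}[Choice of the parameters]
An absolute constant $\kappa\le1/100$ is fixed in Lemma \ref{tri}. We then set $\eps=\kappa/1000$. In section \ref{secB}, $\delta$ is chosen as a small absolute multiple of $\eps^2$. We write
\[ s_0=s_n-\delta,\qquad\sigma=s_n-1\in\{3/4,1\}, \]
and note that $s_0-n/2>2/5$ and $s_0>17/10$.
\end{Rem}

Fix $M\ge1$ and a compact set $\mathcal K\subset\mathcal O$. A solution of \eqref{sys} on $[0,T]$, $T\le1$, is \emph{controlled} if it takes values in $\mathcal K$, is continuous in $\Hc^{s_0}$, and satisfies
\[ \sup_t\|U[t]\|_{s_0}\le M,\qquad\int_0^T\B_U\le M . \]
Implicit constants may depend on $M$, $\mathcal K$ and the system. Outside a compact neighbourhood of $\mathcal K$, we extend the coefficients to $\R^m$ so that they have bounded derivatives and $g$ is uniformly Lorentzian.

We say that $U$ is \emph{dispersive} if the following holds. Whenever $v$ and $f_2$ have frequency $\mu$ and $\Box_Uv=f_1+f_2$,
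\begin{equation}\label{disp}
\|\partial v\|_{L^2L^\infty}\lesssim\mu^{\sigma+7\eps/10}\big(\|\partial v\|_{L^\infty L^2}+\mu^{-\eps}\|f_1\|_{L^1L^2}+\mu^\sigma\|f_2\|_{L^2L^1}\big).
\end{equation}

\begin{Prop}[Energy estimate]\label{PA}
Let $s_0\le r\le3$ and let $U$ be a smooth controlled solution, with $T$ small in terms of $M,\mathcal K$. Then $\sup_t\|U[t]\|_r\lesssim\|U[0]\|_r$. Moreover, for $\varpi_\lambda=\min(1,\lambda/\lambda_1)^{\eps/2}$ and any $\lambda_1\ge1$,
\begin{equation}\label{tail}
\sup_t\sum_\lambda\varpi_\lambda\|U_\lambda[t]\|_r^2\lesssim\sum_\lambda\varpi_\lambda\|U_\lambda[0]\|_r^2+\lambda_1^{-\eps/2}\|U[0]\|_r^2 .
\end{equation}
\end{Prop}

\begin{Prop}[Difference estimate]\label{PC}
Let $U,U'$ be controlled solutions, with $U$ dispersive. If $T$ is small in terms of $M$, $\mathcal K$ and the constant in \eqref{disp}, then
\[ \sup_t\|(U-U')[t]\|_{1/2}\lesssim\|(U-U')[0]\|_{1/2}. \]
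\end{Prop}

\begin{Prop}[Estimate of the control norm]\label{PB}
A smooth controlled solution with data in $\mathcal D$ is dispersive, and $\|\B_U\|_{L^2}\lesssim1$.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal K$ be a compact neighbourhood of $\mathcal K_0$ and let $M=M_0+1$. Take data in $\mathcal D$, and assume that the smooth solution is controlled on a short interval $[0,T]$.

Proposition \ref{PB} gives $\int\B_U\lesssim T^{1/2}$. Proposition \ref{PA} with $r=s$, together with the equation at low frequencies, gives $\|U[t]-U[0]\|_{s_0}\le C(\lambda)T+C\lambda^{s_0-s}$ for every $\lambda$. The conditions defining a controlled solution therefore hold with room to spare if $T\le T(M,\mathcal K,s)$. The estimate with $r=3>n/2+1$ allows the smooth solution to be continued. By a continuity argument, it exists and is controlled up to a uniform time.

Let a sequence of such data converge in $\Hc^s$. The solutions converge in $C([0,T];\Hc^{1/2})$ by Proposition \ref{PC}. Their high frequencies are uniformly small in $\Hc^s$ by \eqref{tail}, so they converge in $C([0,T];\Hc^s)$. The limit solves \eqref{sys} and inherits all the bounds. The same argument then gives continuity of the solution map.

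For uniqueness, apply Proposition \ref{PC}, on successive short intervals, to the smooth approximations and to any other solution in the stated class.
\end{proof}

\section{General inequalities}\label{secI}

In sections \ref{secI} and \ref{secE}, $U$ and $U'$ are controlled solutions and $W=U-U'$. We treat two cases together:
\[ \text{(I)}\quad U'=U,\ \ V=U,\ \ s_0\le r\le3;\qquad\qquad\text{(II)}\quad V=W,\ \ r=1/2 . \]
We set
\[ X=\sup_t\|V[t]\|_r,\qquad\B=\B_U+\B_{U'},\qquad\B_\nu=\min(\nu^\eps\B,\nu^{3/5}). \]
The letter $Y$ stands for $U$ or $U'$, and $c$ for any smooth function of $(U,U')$.

\subsection{Functional inequalities}

We use three standard facts \cite{BCD}.
\begin{itemize}
\item Multiplication by $c$ is bounded on $H^a$ for $|a|\le s_0$.
\item $H^a\cdot H^b\subset H^{a+b-n/2}$ if $a,b<n/2$ and $a+b>0$.
\item $\|\partial U\otimes\partial U\|_{H^{a-b}}\lesssim\|\partial U\|_{H^a}\|\partial U\|_{B^{-b}_{\infty,\infty}}$ if $0<b<a$.
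\end{itemize}
We gather the wave equation and the differentiated constraints into one operator:
\[ \E_Uy=\big(\Box_Uy,\ C^\alpha\partial_\alpha\nabla y,\ C^\alpha\partial_\alpha\partial_ty-C^0\Box_Uy\big)=(\partial_t^2y,0,0)+E(U)\nabla\partial y . \]
Then $\E_YY=\mathcal F(Y,\partial Y)$, where $\mathcal F$ is a polynomial of degree two in $\partial Y$ and $\mathcal F(0,0)=0$.

\begin{Lem}\label{basic}
The function $Y$ is bounded in $C^{2/5}_{t,x}$, and
\begin{equation}\label{b1}
\|\partial^jY_\nu\|_{L^\infty}\lesssim\nu^{j-1}\B_\nu\ \ (j\le2),\qquad\|\partial^jS_\nu(c\,\partial Y)\|_{L^\infty}\lesssim\nu^j\B_\nu\ \ (j\le1),\qquad\|\partial Y\|_{L^8}^2\lesssim\B .
\end{equation}
If $P=\phi(D/\nu)$ with $\phi\in C_c^\infty(\R^n\setminus\{0\})$, then
\begin{equation}\label{b2}
\|[P,c]\partial Y\|_{L^\infty}+\|[S_\nu,c]\partial Y\|_{L^\infty}\lesssim\nu^{-1/3}\B,\qquad\|[P,c]\partial V\|_{L^2}\lesssim\nu^{3/5-r}X .
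\end{equation}
In case {\rm(I)}, $\nu^{3/5}$ can be replaced by $\B_\nu$. In case {\rm(II)},
\begin{equation}\label{b3}
\|[P,c]W\|_{L^2}\lesssim\nu^{(n-1)/2-s_0}X .
\end{equation}
\end{Lem}

\begin{proof}
For $j\le1$, the first bound in \eqref{b1} follows from Bernstein's inequality and the definition of $\B$. It implies the H\"older bound. By interpolation, $\|\partial Y_\nu\|_{L^8}\lesssim\nu^{(1-s_0)/4}\nu^{3/20}(\nu^\eps\B)^{1/2}$, which is summable in $\nu$.

For the commutators, write
\begin{equation}\label{comm}
[P,c]f=[P,c]f_{\sim\nu}+P(c_{\sim\nu}f_{\ll\nu})+\sum_{\mu\gg\nu}P(c_{\sim\mu}f_\mu).
\end{equation}
The operator $[P,c]$ has norm $O(\B_\nu/\nu)$ on every $L^q$, which handles the first term in all cases. For the other two terms we argue as follows.
\begin{itemize}
\item For the $L^\infty$ bound, use $\|c_\mu\|_{L^\infty}\lesssim\mu^{-2/5}$. The same argument applies to $S_\nu$.
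\item In case (I), use $\|c_\mu\|_{L^2}\lesssim\mu^{-r}X$ and place $\partial U$ in $L^\infty$.
\item In case (II), use $\|c_\mu\|_{L^2}\lesssim\mu^{-s_0}$ and Bernstein's inequality, from $L^2$ to $L^\infty$ for $f_{\ll\nu}$ and from $L^1$ to $L^2$ for the last sum.
\end{itemize}

The bound on $S_\nu(c\,\partial Y)$ follows from \eqref{b2} and from $c\,\partial Y\in H^{s_0-1}$. Finally, by the equation, $\partial(c\,\partial Y)$ is a sum of terms $\nabla(c'\partial Y)$ and of terms at most quadratic in $(\partial U,\partial U')$. The latter are $O(\B)$ in $L^4$ and $O(1)$ in $L^2$. Bernstein's inequality gives the remaining bounds in \eqref{b1}.
\end{proof}

Applying \eqref{b2} to $P_\nu\Delta^{-1}\nabla\cdot(\nabla g(U))$, we also get, for $\nu\ge2$,
\begin{equation}\label{b4}
g_\nu:=P_\nu\,g(U)=\mathrm dg(U)[U_\nu]+O_{L^\infty}(\nu^{-4/3}\B).
\end{equation}

\begin{Def}
A function $y$ with frequency $\nu$ is a \emph{wave of size $\alpha(t)$ in $L^q$} if
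\[ \|\partial y\|_{L^q}+\nu^{-3/4}\|\E_Uy\|_{L^q}\lesssim\alpha . \]
A function $w$ with frequency $\lambda$ is a \emph{half-wave of size $\alpha$} if $\|w\|_{L^2}+\lambda^{-3/4}\|(\partial_t+ip_+(U,D))w\|_{L^2}\lesssim\alpha$.
\end{Def}

\begin{Lem}\label{waves}
The function $V_\nu$ is a wave of size $\nu^{1-r}X$ in $L^2$. If $\|W\|_{L^\infty}\le\nu^{-1/4}$, then $Y_\nu$ is a wave of size $\nu^\eps\B$ in $L^\infty$, and
\begin{equation}\label{w1}
\|C^\alpha(U)\partial_\alpha Y_\nu\|_{L^\infty}\lesssim\nu^{\eps-1/4}\B .
\end{equation}
Moreover
\begin{equation}\label{w2}
\|\Box_UU_\nu\|_{L^2}\lesssim\nu^{1-s_0+\eps}\B_U .
\end{equation}
\end{Lem}

\begin{proof}
For any $y$,
\[ \E_Uy_\nu=-[\nabla P_\nu,E]\,\partial y+P_\nu\big(\nabla E\,\partial y+\E_Uy\big), \]
and the commutator is estimated by \eqref{b2}.

For $y=U$, the last parenthesis is $O(\B)$ in $L^4$, $O(X)$ in $H^{r-8/5}$ (in case (I)), and $O(\B_U)$ in $H^{s_0-1-\eps}$. For $y=W$, it is a sum of terms $c\,\partial Y\partial W$, $c\,W\nabla\partial U'$, $c\,W\partial U'\partial U'$ and of lower order terms. All of these are $O(X)$ in $H^{s_0-3/2-n/2}\subset H^{r-8/5}$.

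This proves the wave properties of $V_\nu$ and $U_\nu$, and \eqref{w2}. The bound \eqref{w1} for $Y=U$ follows from the constraint and \eqref{b2}. For $Y=U'$, the same bounds hold with coefficients evaluated at $U'$, and these differ from the coefficients at $U$ by $O(\nu^{-1/4})$.
\end{proof}

\subsection{Identities for the wave symbol}

In this subsection the state $U$ is frozen. Let $\Pi_\pm(U,\xi)$ be the orthogonal projection onto $K(U,\zeta^\pm)$. It is smooth by (N1).

\begin{Lem}\label{half}
Set $y^\pm=\pm\frac i2|D|_U^{-1}(\partial_t+ip_\mp(D))y$. Then
\[ y=y^++y^-,\qquad\partial y=i\zeta^+(D)y^++i\zeta^-(D)y^-. \]
The functions $(\partial_t+ip_\pm(D))y^\pm$ and $|D|(1-\Pi_\pm(D))y^\pm$ are obtained from $\E_Uy$ by smooth multipliers that are homogeneous of degree $-1$.
\end{Lem}

\begin{proof}
Only the claim about $\Pi_\pm$ is not immediate. We have $1-\Pi_\pm=C^\dagger C(\zeta^\pm)$, where the pseudo-inverse $C^\dagger$ is smooth by (N1), and
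\[ iC(\zeta^\pm)(\partial_t+ip_\mp)y=(\partial_t+ip_\mp)C^\alpha\partial_\alpha y-C^0\Box_Uy .\qedhere \]
\end{proof}

Now freeze $\xi\ne0$ as well, and put $\omega=\Gamma\xi/|\Gamma\xi|$. We define
\[ L=\partial_t+(\mathsf v+\Gamma\omega)\cdot\nabla,\qquad\underline L=\partial_t+(\mathsf v-\Gamma\omega)\cdot\nabla,\qquad\nabla^\perp=(I-\omega\otimes\omega)\Gamma\nabla,\qquad\Delta_\perp=\nabla^\perp\cdot\nabla^\perp . \]
Then $L=\partial_t+\nabla_\xi p_+\cdot\nabla$ and $\Box_U=L\underline L-\Delta_\perp$. A \emph{null form} is a linear form $\mathfrak n(U,\xi)[\partial y]$, smooth in $(U,\xi)$, that vanishes when $\partial y\in\zeta^+\otimes K(U,\zeta^+)$.

\begin{Lem}\label{tang}
Every null form is a linear combination, with smooth coefficients, of $Ly$, $\nabla^\perp y$ and $C^\alpha\partial_\alpha y$. Moreover, for $\varrho>0$,
\begin{equation}\label{div}
\nabla^\perp=L\,J_\varrho\underline L+\nabla^\perp e^{\varrho^2\Delta_\perp}-J_\varrho\Box_U,\qquad J_\varrho=-\int_0^{\varrho^2}\nabla^\perp e^{\varsigma\Delta_\perp}\,d\varsigma .
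\end{equation}
The operators $\varrho^{-1}J_\varrho$ and $\varrho\nabla^\perp e^{\varrho^2\Delta_\perp}$ have the form
\begin{equation}\label{aver}
y\mapsto\int y\big(x+\varrho\,\Gamma(I-\omega\otimes\omega)x'\big)\,\mathsf m(x')\,dx',
\end{equation}
where $\mathsf m$ is a fixed integrable function with finite moments of all orders.
\end{Lem}

\begin{proof}
The vector fields $L$ and $\nabla_j^\perp$ span the annihilator of $\zeta^+$. The linear map $\partial y\mapsto(Ly,\nabla^\perp y,C^\alpha\partial_\alpha y)$ therefore has kernel $\zeta^+\otimes K$. By (N1) its rank is constant, so it has a smooth pseudo-inverse. This proves the first claim.

Identity \eqref{div} follows from $J_\varrho\Delta_\perp=\nabla^\perp(1-e^{\varrho^2\Delta_\perp})$. The operator $e^{\varrho^2\Delta_\perp}$ has the form \eqref{aver} with $\mathsf m$ a Gaussian. Integrating by parts in $x'$, and then integrating in $\varsigma$, gives the last claim.
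\end{proof}

\subsection{A trilinear inequality}

Let $\mathcal N(y,v)$ be any of the expressions
\[ \mathrm dg^{\alpha\beta}(U)[y]\,\partial_\alpha\partial_\beta v,\qquad\mathrm dg^{\alpha\beta}(U)[v]\,\partial_\alpha\partial_\beta y,\qquad Q(U)(\partial y,\partial v). \]
They contain no second time derivative, since $g^{00}=1$.

\begin{Lem}\label{tri}
There is an absolute constant $\kappa\in(0,1/100]$ with the following property. Let $\lambda$ be large and $\lambda^{1-\kappa}\lesssim\nu,\mu\lesssim\lambda^{1+\kappa}$. Assume that:
\begin{itemize}
\item $y$ has frequency $\nu$, is a wave of size $\nu^\eps\B$ in $L^\infty$, and satisfies $\|\partial y\|_{L^\infty}\lesssim\nu^{3/5}$;
\item $v$ has frequency $\mu$ and is a wave of size $1$ in $L^2$;
\item $w$ has frequency $\lambda$ and is a half-wave of size $1$.
\end{itemize}
Then, for $t\le T$,
\[ \Big|\int_0^t\langle\mathcal N(y,v),w\rangle_{L^2}\Big|\lesssim\lambda^{-\kappa}. \]
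\end{Lem}

\begin{proof}
In this proof, $C$ and $C_1$ are absolute constants. H\"older's inequality gives the bound $\lambda^{C\kappa}$. It is enough to improve it by a fixed power of $\lambda$.

\emph{Freezing the coefficients.} Let $\chi$ be a real Schwartz function on $\R^{1+n}$, with compact spectrum and $\int\chi^3=1$. Set $\chi_q=\chi(\sqrt\lambda(\cdot-q))$ and insert $1=\lambda^{(n+1)/2}\int\chi_q^3\,dq$ in the integral. We extend $U$ as a constant in time on each side of $[0,T]$.

Since $U\in C^{2/5}$, replacing $U$ by $U(q)$ in the presence of $\chi_q$ makes a relative error $O(\lambda^{-1/5})$, with a rapidly decreasing weight in place of $\chi_q$. Commuting $\chi_q$ with derivatives or with $p_+(U(q),D)$ makes a smaller error. Therefore $\chi_qy$, $\chi_qv$ and $\chi_qw$ satisfy the hypotheses for the constant state $U(q)$, with relative errors $\lambda^{-1/5}$ in their equations. At each time, the sizes of $\chi_qv$ and $\chi_qw$ are bounded in $L^2(\lambda^{(n+1)/2}dq)$.

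The estimates below consist of time integrals and boundary terms, each bilinear in these two sizes at a fixed time. By the Cauchy-Schwarz inequality in $q$, we may thus assume that $U$ is constant.

By Lemma \ref{half}, up to an error $O(\lambda^{-1/5+C\kappa})$, we may replace $y$ and $v$ by $\Pi_\pm y^\pm$ and $\Pi_{\pm'}v^{\pm'}$. Then $\mathcal N$ becomes a bilinear multiplier acting on $(y^\pm,v^{\pm'})$. Its entries are finite sums
\[ |\eta|^j|\xi|^{2-j}\sum_l m_l(\pm\hat\eta)\,m'_l(\pm'\hat\xi),\qquad0\le j\le2, \]
where $\hat\xi=\xi/|\xi|$. When $\pm\hat\eta=\pm'\hat\xi$, the covectors $\zeta^\pm(\eta)$ and $\zeta^{\pm'}(\xi)$ are collinear, so these sums vanish by (N2).

Let $\theta\in(0,1)$. We decompose $\pm\hat\eta$ and $\pm'\hat\xi$ by a smooth partition of unity associated with caps of radius $\theta$.

\emph{Neighbouring caps.} Consider a pair of caps at distance $O(\theta)$ from a direction $\omega_k$. Subtracting the vanishing quantity $\sum_lm_l(\omega_k)m_l'(\omega_k)$ produces in each term a factor $m_l-m_l(\omega_k)$ or $m'_l-m'_l(\omega_k)$. On a sector of a dyadic annulus, such a factor has a kernel of $L^1$ norm $O(\theta)$, as one sees by rescaling the sector to unit size.

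The output frequencies lie within $O(\lambda^{1+\kappa}\theta)$ of the line $\R\omega_k$. These sets overlap $O(\lambda^{2\kappa})$ times on the spectrum of $w$. By Plancherel's theorem, these pairs contribute $O(\lambda^{C\kappa}\theta)$ in total.

\emph{Separated caps.} The resonance function is
\[ \Omega=p_+(\xi+\eta)-p_\pm(\eta)-p_{\pm'}(\xi)=|\xi+\eta|_U-(\pm|\eta|_U\pm'|\xi|_U). \]
On the remaining pairs,
\[ \big||\xi+\eta|_U^2-(\pm|\eta|_U\pm'|\xi|_U)^2\big|\gtrsim\nu\mu\theta^2,\qquad\text{hence}\qquad|\Omega|\gtrsim\lambda^{1-\kappa}\theta^2 . \]
Let $\mathcal N'$ be this part of the multiplier, localized to output frequency $\lambda$. Let $\mathcal M$ be the bilinear multiplier with symbol $\mathcal N'/(i\Omega)$. Each derivative of this symbol costs at most $\lambda^{-1+C\kappa}\theta^{-2}$. Its kernel therefore has $L^1$ norm $O(\lambda^{1+C\kappa}\theta^{-C_1})$, which bounds $\mathcal M$ from $L^\infty\times L^2$ to $L^2$. Now
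\[ \mathcal N'(y^\pm,v^{\pm'})=(\partial_t+ip_+)\mathcal M(y^\pm,v^{\pm'})-\mathcal M\big((\partial_t+ip_\pm)y^\pm,v^{\pm'}\big)-\mathcal M\big(y^\pm,(\partial_t+ip_{\pm'})v^{\pm'}\big). \]
Pair this with $w$ and integrate the first term by parts. The time integrals are $O(\lambda^{-1/5+C\kappa}\theta^{-C_1})$. The boundary terms are $O(\lambda^{-2/5+C\kappa}\theta^{-C_1})$, by the uniform bound on $\partial y$.

Choose $\theta=\lambda^{-a}$ with $a=1/(5C_1+5)$. The total is $O(\lambda^{-a+C\kappa})$, and it remains to take $\kappa$ small.
\end{proof}

\section{Energy estimates}\label{secE}

We now prove Propositions \ref{PA} and \ref{PC}. Fix a large $\lambda$. Until section \ref{concl}, we assume that
\begin{equation}\label{close}
\|W\|_{L^\infty_{t,x}}\le\lambda^{-1/3}.
\end{equation}
Lemma \ref{waves} then applies to $Y_\nu$ for all $\nu\lesssim\lambda^{1+\kappa}$. Let $\Lambda\sim\lambda^{1-\kappa}$ be dyadic, and set
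\[ Z=Q(U)(\partial U+\partial U',\cdot),\qquad Z^\flat=S_\Lambda Z,\qquad g^\flat=S_\Lambda g(U),\qquad\Pi^\flat=\Pi_+(S_\Lambda U,\xi). \]
We denote by $\Box^\flat$, $p^\flat_\pm$, $\zeta^{\flat\pm}$, $L^\flat$ and $|\xi|_\flat$ the objects associated with the metric $g^\flat$. We write $Z^\flat(\zeta)$ for the matrix $k\mapsto Z^\flat(\zeta\otimes k)$, and define $G$ by
\begin{equation}\label{defG}
\Box^\flat V=Z^\flat\partial V+G .
\end{equation}

\subsection{Construction of the multiplier}

Define
\[ z=\tfrac12\nabla_x\cdot\nabla_\xi p_+^\flat-\frac{L^\flat p_-^\flat+Z^\flat(\zeta^{\flat+})\Pi^\flat}{2|\xi|_\flat},\qquad\mathcal Ta=L^\flat a-\nabla_xp_+^\flat\cdot\nabla_\xi a+az . \]
A symbol on $\{|\xi|\sim\lambda\}$ belongs to the class $S(A)$ if
\[ |\partial_x^\alpha\partial_\xi^\beta a|\lesssim A\,\Lambda^{|\alpha|}(\Lambda^{10\eps}/\lambda)^{|\beta|}\qquad\text{for all }\alpha,\beta . \]
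We put $\hbar=\Lambda^{1+10\eps}/\lambda$ and $\sfb=\Lambda^{10\eps}\B_\Lambda$, so that
\begin{equation}\label{hb}
(\hbar^{1/2}+\lambda^{-1/5})\,\sfb\lesssim\lambda^{-\eps}\B,\qquad\sfb\lesssim\lambda^{3/4}.
\end{equation}

\begin{Intuit}
For $a=\varphi(\xi/\lambda)I$, the quantity $\mathcal Ta$ is a null form in $\partial S_\Lambda Y$, of size $\Lambda^\eps\B$. By Lemma \ref{tang}, the contribution of $Y_\nu$ is, up to a summable error, the derivative along $L$ of a small symbol. We subtract this symbol from $a$. The correction interacts with the higher frequencies through null forms again, so the procedure can be repeated.
\end{Intuit}

\begin{Lem}\label{symb}
Let $\eta>0$. There is a matrix symbol $a(t,x,\xi)$, supported in $\{\lambda/3\le|\xi|\le3\lambda\}$, such that
\[ a\in S(1),\qquad\partial_{t,x}a\in S(\sfb),\qquad|a-\varphi(\xi/\lambda)I|\le\eta,\qquad|\mathcal Ta|\le C(\eta)\B . \]
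\end{Lem}

\begin{proof}
Since $\mathcal T$ commutes with dilations in $\xi$, we rescale to $|\xi|\sim1$.

\emph{The terms of $\mathcal T$ are null forms.} For $k\in K(U,\zeta^+)$, (N2) gives $\mathrm dp_+[k]=0$. Consider
\[ \mathrm dp_+[\nabla y],\qquad\sum_j\mathrm d(\partial_{\xi_j}p_+)[\partial_jy],\qquad\mathrm dp_-[Ly],\qquad Q(\partial y,\zeta^+\otimes\Pi_+\cdot). \]
All of these are null forms. For the second we use Euler's identity $\xi\cdot\nabla_\xi p_+=p_+$, and for the last we use (N2).

By \eqref{b2}, and since $S_\Lambda U-U$ and $g^\flat-g$ are $O(\Lambda^{-2/5})$, the entries of $\nabla_xp_+^\flat$ and of $z$ are sums of null forms $\mathfrak n(U,\xi)[\partial S_\Lambda Y]$, up to $O(\B)$. Lemma \ref{tang} and \eqref{w1} then give, when $|a|+|\nabla_\xi a|\lesssim1$,
\begin{equation}\label{Ta}
\mathcal Ta=L^\flat a+\sum_Y\sum_{\nu\le\Lambda}\big(A_0[a]\,LY_\nu+A_1[a]\cdot\nabla^\perp Y_\nu\big)+O(\B).
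\end{equation}
Here $A_0[a]$ and $A_1[a]$ depend on the choice of $Y$ and are linear in $(a,\nabla_\xi a)$, with coefficients that are smooth functions of $(U,\xi)$. Let $[a]$ denote the $C^{1/5}_{t,x,\xi}$ norm of $(a,\nabla_\xi a)$. Then $\|A_j[a]\|_{C^{1/5}}\lesssim[a]$.

\emph{The recursion.} Let $\nu_0$ be large. We define $a=\varphi I+\sum_{\nu_0\le\nu\le\Lambda}a_\nu$ by induction on $\nu$, and write $a_{<\nu}=\varphi I+\sum_{\nu_0\le\nu'<\nu}a_{\nu'}$. Extend $A_j[a_{<\nu}]$ as a constant in time on each side of $[0,T]$. Let $A_j^\nu$ be its mollification in $(t,x,\xi)$ at scale $\nu^{-10\eps}$, by a compactly supported kernel. With $\varrho=\nu^{-1+10\eps}$, set
\[ a_\nu=-\sum_Y\big(A_0^\nu\,Y_\nu+A_1^\nu\cdot J_\varrho\underline LY_\nu\big). \]
To evaluate this at $(t,x,\xi)$, the operator $J_\varrho\underline L$ is frozen at $(S_\nu U(t,x),\xi)$.

By \eqref{aver}, each derivative with respect to the frozen parameters costs $\varrho\nu=\nu^{10\eps}$. Hence \eqref{b1} gives, for $j\le1$,
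\begin{equation}\label{anu}
|\partial_{t,x}^j\partial_x^\alpha\partial_\xi^\beta a_\nu|\lesssim[a_{<\nu}]\,\nu^{j+|\alpha|+10\eps(1+|\beta|)}\,\nu^{-1}\B_\nu .
\end{equation}
Since $\nu^{-1}\B_\nu\le\nu^{-2/5}$, this implies $[a_\nu]\lesssim\nu^{-1/10}[a_{<\nu}]$. The norms $[a_{<\nu}]$ are therefore bounded, and $[a-a_{<\nu}]\lesssim\nu^{-1/10}$. The support in $\xi$ grows by at most $\sum_{\nu\ge\nu_0}\nu^{-10\eps}$. For large $\nu_0$, this proves all the claims except the last one.

\emph{The transport equation.} Apply $L^\flat$ to $a_\nu$. When the derivative falls on $A_j^\nu$ or on $S_\nu U$, we obtain $O(\nu^{3/5}\nu^{-1+21\eps}\B)$. In the other terms we replace $L^\flat$ by the frozen operator $L$, whose coefficients differ from those of $L^\flat$ by $O(\nu^{-2/5})$. Thus
\[ L^\flat a_\nu=-\sum_Y\big(A_0^\nu\,LY_\nu+A_1^\nu\cdot LJ_\varrho\underline LY_\nu\big)+O(\nu^{-1/5}\B). \]
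We now use \eqref{div}. Its last two terms satisfy
\[ |\nabla^\perp e^{\varrho^2\Delta_\perp}Y_\nu|\lesssim\varrho^{-1}\nu^{\eps-1}\B=\nu^{-9\eps}\B,\qquad|J_\varrho\Box Y_\nu|\lesssim\varrho\,(\nu^{3/4}+\varrho^{2/5}\nu)\,\nu^\eps\B\lesssim\nu^{-1/5}\B . \]
In the second bound, $\Box$ has frozen coefficients. We have used Lemma \ref{waves}, and the H\"older continuity of $U$ to unfreeze them in \eqref{aver}.

Finally, $A_j^\nu-A_j[a]=O(\nu^{-2\eps})$, while $|\partial Y_\nu|\le\nu^\eps\B$. So $L^\flat a_\nu$ cancels the term of index $\nu$ in \eqref{Ta} up to $O(\nu^{-\eps}\B)$, which is summable. The terms with $\nu<\nu_0$ contribute $O(\nu_0^\eps\B)$.
\end{proof}

\subsection{The localized energy}

Let $\widetilde V$ be a smooth truncation of $V$ in frequency, equal to $V$ for $\lambda/8\le|\xi|\le8\lambda$ and to zero outside $\lambda/16\le|\xi|\le16\lambda$. Set
\[ e_\lambda(t)=\|V_\lambda[t]\|_r^2,\qquad\tilde e_\lambda=\sum_{\lambda/32\le\mu\le32\lambda}e_\mu,\qquad\sx=\lambda^{1-r}X . \]

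\begin{Lem}\label{loc}
There is a half-wave $w$ of frequency $\lambda$ and size $\sx$, with
\[ \|w\|_{L^2}\lesssim\|\partial\widetilde V\|_{L^2},\qquad\|w\|_{L^\infty}\lesssim\lambda^{60\eps}\|\partial\widetilde V\|_{L^\infty}, \]
such that
\[ e_\lambda(t)\le\frac{\tilde e_\lambda(t)}{100}+C\Big(\tilde e_\lambda(0)+\int_0^t\B\,\tilde e_\lambda+\lambda^{-\eps}X^2+\lambda^{2r-2}\Big|\int_0^t\langle G,w\rangle\Big|\Big). \]
\end{Lem}

\begin{proof}
We use the left quantization. Homogeneous symbols are cut off outside a wide annulus $|\xi|\sim\lambda$, which changes the identities below by $O(\lambda^{-\infty})$. After rescaling, $S(1)$ is the standard semiclassical class with parameter $\hbar$. We thus have the following facts \cite[Ch.~4--5]{Zw}.
\begin{itemize}
\item If $a\in S(A)$, then $\|\Op(a)\|_{L^2\to L^2}\lesssim\sup|a|+\hbar^{1/2}A$.
\item If $\partial_\xi^Ja\in S(A)$ and $\partial_x^Ja'\in S(A')$, the expansion of $\Op(a)\Op(a')$ up to order $J-1$ has a remainder of norm $O(AA')$. The adjoint has a similar expansion.
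\end{itemize}
By \eqref{b1}, $\partial g^\flat$ and $Z^\flat$ belong to $S(\B_\Lambda)$, and their first derivatives belong to $S(\Lambda\B_\Lambda)$. We write $\equiv$ for equality up to $O_{L^2}(\lambda^{-\eps}\B\,\sx)$.

Set $\psi=\partial_t\widetilde V+i\Op(p_-^\flat)\widetilde V$. Since $V$ is real, $\overline\psi=\partial_t\widetilde V+i\Op(p_+^\flat)\widetilde V$. Lemmas \ref{waves} and \ref{half} give, up to errors $O_{L^2}(\lambda^{-1/4}\sx)$,
\begin{equation}\label{psi}
\partial\widetilde V=\Op\Big(\frac{\zeta^{\flat-}}{2|\xi|_\flat}\Big)\overline\psi-\Op\Big(\frac{\zeta^{\flat+}}{2|\xi|_\flat}\Big)\psi,\qquad\psi=\Op(\Pi^\flat)\psi,\qquad\lambda^{-1}\big(\partial_t+i\Op(p_+^\flat)\big)\psi=0 .
\end{equation}
More precisely, the composition formula and \eqref{hb} give
\[ \big(\partial_t+i\Op(p_+^\flat)\big)\psi\equiv\Box^\flat\widetilde V+i\Op(L^\flat p_-^\flat)\widetilde V . \]

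Let $\mathcal P=\partial_t+i\Op(p_+^\flat)+\frac12\Op(\nabla_x\cdot\nabla_\xi p_+^\flat)$. The operator $\mathcal P-\partial_t$ is skew-adjoint up to $O(\hbar\sfb)$. The coefficients in \eqref{defG} have spectrum in $\{|\xi|\lesssim\Lambda\}$, so $\Op(a)\Box^\flat\widetilde V=\Op(a)(Z^\flat\partial\widetilde V+G)$. Commuting $\mathcal P$ with $\Op(a)$ and using \eqref{psi}, we obtain
\[ \mathcal P\Op(a)\psi\equiv\Op(\mathcal Ta)\psi+\Op(az')\overline\psi+\Op(a)G,\qquad z'=\frac{L^\flat p_-^\flat+Z^\flat(\zeta^{\flat-})}{2|\xi|_\flat}. \]

The term containing $\overline\psi$ is non-resonant. Let $a'=iaz'/(2|\xi|_\flat)$. Then $a'\in S(\sfb/\lambda)$ and $\partial_{t,x}a'\in S(\hbar\sfb)$. By the conjugate of the last relation in \eqref{psi},
\[ \mathcal P\Op(a')\overline\psi\equiv\Op\big(i(p_+^\flat-p_-^\flat)a'\big)\overline\psi=-\Op(az')\overline\psi . \]
Hence $\phi=\Op(a)\psi+\Op(a')\overline\psi$ satisfies $\mathcal P\phi\equiv\Op(\mathcal Ta)\psi+\Op(a)G$. Since $\mathcal Ta\in S(\sfb)$ and $|\mathcal Ta|\lesssim\B$, we have $\|\Op(\mathcal Ta)\|\lesssim\B$. With $w=\Op(a)^*\phi$, it follows that
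\[ \|\phi(t)\|_{L^2}^2\le\|\phi(0)\|_{L^2}^2+C\int_0^t\B\,\|\partial\widetilde V\|_{L^2}^2+C\lambda^{-\eps}\sx^2+2\Big|\int_0^t\langle G,w\rangle\Big| . \]

On the other hand, $\|\phi-P_\lambda\psi\|_{L^2}\lesssim(\eta+\hbar^{1/2}+\sfb/\lambda)\|\psi\|_{L^2}$. By \eqref{psi}, we also have $\|\partial V_\lambda\|_{L^2}\lesssim\|P_\lambda\psi\|_{L^2}+\lambda^{-1/4}\sx$. We fix $\eta$ small, and the inequality follows for large $\lambda$.

It remains to check the properties of $w$. The commutators of $\partial_t+i\Op(p_+^\flat)$ with $\Op(a)$ and $\Op(a)^*$ are $O(\sfb)$. The same operator applied to $\Op(a')\overline\psi$ gives $O(\sfb\,\sx)$. Moreover $p_+^\flat-p_+=O(\lambda\Lambda^{-2/5})$. By \eqref{hb} and \eqref{psi}, $w$ is a half-wave of size $\sx$. Finally, a symbol in $S(1)$ has kernel $O(\lambda^n\langle\lambda\Lambda^{-10\eps}(x-x')\rangle^{-n-1})$, which gives the $L^\infty$ bound.
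\end{proof}

In the next two subsections we prove that
\begin{equation}\label{source}
\lambda^{2r-2}\Big|\int_0^t\langle G,w\rangle\Big|\lesssim\int_0^t\B\,\tilde e_\lambda+\lambda^{-\eps}X^2 .
\end{equation}
Only the frequencies $\sim\lambda$ of $G$ matter, and errors $O_{L^2}(\lambda^{-\eps}\B\,\sx)$ are acceptable.

\subsection{Estimate of the source for a single solution}

In case (I), with $R=f^\alpha\partial_\alpha U+f$,
\[ G=-\sum_{\nu>\Lambda}\sum_\mu g_\nu\,\partial^2U_\mu+\frac12\sum_{\nu,\mu>\Lambda}Z_\nu\,\partial U_\mu+\frac12\Big(\sum_{\nu>\Lambda}Z_\nu\,\partial S_\Lambda U-Z^\flat\partial U\Big)+R . \]

By \eqref{b2}, the part of $R$ at frequency $\lambda$ is $O(\|\partial\widetilde V\|_{L^2}+\lambda^{-2/5}\sx)$ in $L^2$. By \eqref{b2} again and the symmetry of $Q$, both terms in the parenthesis are equal at frequency $\lambda$ to $2Q(U)(\partial\widetilde V,\partial S_\Lambda U)$, up to acceptable errors. They therefore cancel.

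In the double sums, there are three regions.
\begin{itemize}
\item If $\mu\le\Lambda$, then $\nu\sim\lambda$. The contribution is $O_{L^2}(\lambda^{-r}X\Lambda^{1+\eps}\B)$, which is acceptable.
\item If $\max(\nu,\mu)>\lambda^{1+\kappa}$, then $\nu\sim\mu$. The sum of the $L^2$ norms is at most $\sum\nu^{1-r+\eps}\B X\lesssim\lambda^{-\kappa/2}\B\,\sx$.
\item There remain $O(\log^2\lambda)$ pairs with $\Lambda<\nu,\mu\le\lambda^{1+\kappa}$. By \eqref{b2} and \eqref{b4}, each term is of the form $\mathcal N(U_\nu,U_\mu)$, up to $O_{L^2}(\lambda^{-1/4}\B\,\sx)$. By Lemmas \ref{waves} and \ref{tri}, it contributes $O(\lambda^{-\kappa}\mu^{1-r}X\,\sx)$.
\end{itemize}
In the last region, $\mu^{1-r}\lesssim\lambda^{1-r+2\kappa}$. The proof of Lemma \ref{tri} gives the bound $\lambda^{-a+C\kappa}$ with $a,C$ absolute. We take $\kappa$ so small that this is at most $\lambda^{-3\kappa}$. Then \eqref{source} follows.

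\subsection{Estimate of the source for a difference}

In case (II), set $H=g(U)-g(U')$, which has the form $cW$. Then
\[ \Box_UW=Z\,\partial W-H\,\partial^2U'+R, \]
where $R$ is a sum of terms $c\,\partial W$ and $c\,W(\partial U')^j$ with $j\le2$. For $j\ge1$, the latter are $O(\B X)$ in $L^{12/7}$, by \eqref{b1} and the embedding $H^{1/2}\subset L^3$. With \eqref{b2} and Bernstein's inequality, this gives
\begin{equation}\label{R}
\|R_\mu\|_{L^2}\lesssim\|\partial W_\mu\|_{L^2}+\mu^{1/4}\B X .
\end{equation}

Let $A_{\nu\mu}$ be any of the products $g_\nu\partial^2W_\mu$, $Z_\nu\partial W_\mu$, $H_\mu\partial^2U'_\nu$, and set
\[ \Sigma_\mu=\|W_\mu\|_{L^2L^\infty}+\mu^{-1}\|\partial W_\mu\|_{L^2L^\infty}+\|H_\mu\|_{L^2L^\infty}. \]
Recall that $2-s_0=1-\sigma+\delta$. Placing the factor of frequency $\nu$ in $L^2$, we find for large $\nu$
\begin{equation}\label{Anm}
\|A_{\nu\mu}\|_{L^1L^2}\lesssim\nu^{1-\sigma+\delta}\,\Sigma_\mu\quad(\mu\ll\nu),\qquad\|A_{\nu\mu}\|_{L^\infty L^1}\lesssim\nu^{1/2-\sigma+\delta}X\quad(\mu\sim\nu).
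\end{equation}

\begin{Lem}\label{SW}
If $U$ is dispersive, then $\Sigma_\mu\lesssim\mu^{\sigma-1/2+\eps}X$ for all $\mu$.
\end{Lem}

\begin{proof}
By \eqref{b3} and Bernstein's inequality, $\|H_\mu\|_{L^\infty}\lesssim\|W_\mu\|_{L^\infty}+\mu^{n-s_0-1/2}X$, and $n-s_0\le\sigma+\delta$. It is therefore enough to estimate $\partial W_\mu$. For bounded $\mu$, Bernstein's inequality suffices.

Assume that the bound holds with a constant $A$ at all frequencies below $\mu$. We have
\[ \Box_UW_\mu=[g,P_\mu]\,\partial^2W+P_\mu\big(Z\,\partial W-H\,\partial^2U'+R\big). \]
Using \eqref{comm}, we split this expression according to the frequency of $W$ or $H$.
\begin{itemize}
\item The frequencies $\sim\mu$, together with $R$, give $O(\mu^{1/2+\eps}X)$ in $L^1L^2$, by \eqref{b1} and \eqref{R}.
\item The frequencies $\ll\mu$ give $O(A\mu^{1/2+\eps+\delta}X)$ in $L^1L^2$, by \eqref{Anm}.
\item The frequencies $\gg\mu$ give a function of frequency $\mu$ that is $O(\mu^{1/2-\sigma+\delta}X)$ in $L^2L^1$.
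\end{itemize}
Hence \eqref{disp} yields
\[ \Sigma_\mu\le C\mu^{\sigma-1/2+\eps}X\big(1+A\mu^{\delta-3\eps/10}\big). \]
The induction closes for large $A$ and $\mu$.
\end{proof}

Apart from $R$, which is handled by \eqref{R}, the source $G$ consists of the terms $A_{\nu\mu}$ with $\nu>\Lambda$ and of $H\,\partial^2S_\Lambda U'$. At frequency $\lambda$, this last term is $O_{L^2}(\lambda^{-1/2}X\Lambda^{1+\eps}\B)$, which is acceptable. For the others we consider the same three regions as before, and use $\sigma-1/2\ge1/4$.
\begin{itemize}
\item If $\mu\le\Lambda$, then $\nu\sim\lambda$. By \eqref{Anm} and Lemma \ref{SW}, the total $L^1L^2$ norm is
\[ \lesssim\lambda^{1-\sigma+\delta}\Lambda^{\sigma-1/2+\eps}X\lesssim\lambda^{-\eps}\sx . \]
\item If $\nu\sim\mu\gtrsim\lambda^{1+\kappa}$, we use $\|w\|_{L^2L^\infty}\lesssim\lambda^{\sigma+1/2+61\eps}X$. The contribution to $\int\langle G,w\rangle$ is
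\[ \lesssim\lambda^{(1+\kappa)(1/2-\sigma+\delta)}\lambda^{\sigma+1/2+61\eps}X^2\lesssim\lambda^{-\eps}\sx^2 . \]
\item If $\Lambda<\nu,\mu\le\lambda^{1+\kappa}$, then \eqref{b3} and \eqref{close} give $H_\mu=\mathrm dg(U)[W_\mu]+O_{L^2}(\lambda^{-1/3}\mu^{-1/2}X)$. With \eqref{b2} and \eqref{b4}, this reduces $A_{\nu\mu}$ to terms $\mathcal N(Y_\nu,W_\mu)$, up to acceptable errors. Lemma \ref{tri} applies to them as in case (I).
\end{itemize}
This proves \eqref{source} in case (II).

\subsection{Conclusion}\label{concl}

Under \eqref{close}, we have shown that, for large $\lambda$,
\begin{equation}\label{fin}
e_\lambda(t)\le\frac{\tilde e_\lambda(t)}{100}+C\Big(\tilde e_\lambda(0)+\int_0^t\B\,\tilde e_\lambda+\lambda^{-\eps}X^2\Big).
\end{equation}
Assume now that \eqref{close} fails, which can only happen in case (II). Bernstein's inequality gives
\begin{equation}\label{Winf}
\|W\|_{L^\infty}\lesssim\lambda^{(n-1)/2}X+\lambda^{n/2-s_0}.
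\end{equation}
Since $n/2-s_0<-2/5$, we get $X\gtrsim\lambda^{-1/3-(n-1)/2}$. Then $e_\lambda^{1/2}\lesssim\lambda^{1/2-s_0}\lesssim\lambda^{-1/15}X$, so \eqref{fin} holds in this case too.

Sum \eqref{fin} over $\lambda\ge\lambda_1$. At lower frequencies, integrating the equation gives $e_\lambda(t)^{1/2}\le e_\lambda(0)^{1/2}+C(\lambda_1)TX$. Gronwall's lemma yields
\[ X^2\lesssim\|V[0]\|_r^2+\big(\lambda_1^{-\eps}+C(\lambda_1)T^2\big)X^2 . \]
We choose $\lambda_1$ large and then $T$ small. This proves Proposition \ref{PC} and the first part of Proposition \ref{PA}.

For \eqref{tail}, we sum \eqref{fin} with the slowly varying weights $\varpi_\lambda$ and apply Gronwall's lemma again. The bounded frequencies and the terms $\lambda^{-\eps}X^2$ contribute $O(\lambda_1^{-\eps/2}X^2)$. \qed

\section{Estimate of the Besov norm}\label{secB}

We use the theorem of Smith and Tataru \cite{ST} for vector-valued unknowns with a scalar principal part, the generality in which it is also used in \cite[\S1.2]{AIT}.

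\begin{Theo}[Smith-Tataru]\label{thST}
Let $s_1>s_n$ and $M_1>0$. Consider $\Box_UU=Q(U)(\partial U,\partial U)$, where the coefficients have bounded derivatives and $g$ is uniformly Lorentzian with space-like time slices. There are $T_1,C>0$ such that data with $\|U[0]\|_{s_1}\le M_1$ have a solution on $[0,T_1]$ with
\[ \sup_t\|U[t]\|_{s_1}+\|\partial U\|_{L^2L^\infty}\le C . \]
For $1\le r\le s_1+1$ and $\rho<r-s_n$, the solutions of $\Box_Uv=0$ satisfy, for any $t_0\in[0,T_1]$,
\[ \sup_t\|v[t]\|_r+\|\langle D\rangle^\rho\partial v\|_{L^2L^\infty}\le C(r,\rho)\|v[t_0]\|_r . \]
\end{Theo}

We first put it in a quantitative form. Set $s_1=s_n+\delta$.

\begin{Lem}\label{short}
There is an absolute constant $C_0$ with the following property. Let smooth data satisfy $\|U[0]\|_{s_0}\le M$ and $\|U[0]\|_{s_1}\le R$, with $R$ large. Then the first equation of \eqref{sys} has a smooth solution on $I=[0,R^{-C_0/\eps}]$, with $\|\partial U\|_{L^1L^\infty}\le R^{-1}$ and $\sup_t\|U[t]\|_{s_0}\lesssim1$. On every subinterval of $I$, and for $v,f_1,f_2$ as in \eqref{disp},
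\begin{equation}\label{disp0}
\|\partial v\|_{L^2L^\infty}\lesssim\mu^{\sigma+\eps/5}\big(\|\partial v\|_{L^\infty L^2}+\|f_1\|_{L^1L^2}+\mu^{\sigma+\eps/5}\|f_2\|_{L^2L^1}\big).
\end{equation}
The implicit constants do not depend on $R$.
\end{Lem}

\begin{proof}
\emph{Rescaling.} Replace $U$ by $U(R^{-2}t,R^{-2}x)$. Since $s_1-n/2\ge1/2$, the new data are bounded in $\Hc^{s_1}$ on each unit ball, and their global norm is $O(R^3)$. Cut them off to a boundedly overlapping family of balls, and let $U^k$ be the solutions given by Theorem \ref{thST}.

To apply that theorem, we add the original coordinates $(t,x)$ as unknowns, cut off on a larger ball. They solve $\Box_Uy=0$. This makes the system autonomous and its right-hand side quadratic in the first derivatives.

The classical energy estimate, Duhamel's formula and the linear estimate with $r=s_1$ give $\|\partial U^k\|_{L^2L^\infty}\lesssim\|U^k[0]\|_{s_1}$. By finite speed of propagation, the $U^k$ glue to a solution on a time interval of fixed length. Summing squares over the balls gives $\|\partial U\|_{L^2L^\infty}\lesssim R^3$. In the same way, with a partition of unity on the data, solutions of $\Box_Uv=0$ satisfy $\|\partial v\|_{L^2B^{1-s_1}_{\infty,\infty}}\lesssim\|v[t_0]\|_1$.

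We now scale back, at the cost of a fixed power of $R$. H\"older's inequality on $I$ gives $\|\partial U\|_{L^1L^\infty}\le R^{-1}$. The classical energy estimates then bound $\|U[t]\|_{s_0}$ and $\|v[t]\|_1$. For $\|v[t_0]\|_1=1$, we have
\[ \|\partial v_\mu\|_{L^2L^\infty}\lesssim R^C\mu^{\sigma+\delta},\qquad\|\partial v_\mu\|_{L^\infty L^\infty}\lesssim\mu^{\sigma+1/2}. \]
Interpolate with weight $\eps/5$ on the second bound, and use H\"older's inequality in time to reach $1/p=1/2-\eps/20$. This gains $|I|^{\eps/20}\le R^{-C}$ if $C_0$ is large. Hence
\begin{equation}\label{hom}
\|\partial v_\mu\|_{L^pL^\infty}\lesssim\mu^{\sigma+\eps/5},\qquad p>2 .
\end{equation}

\emph{The inhomogeneous estimate.} We may assume that $\mu$ is large and $v$ is real. Let $H_\pm$ be the self-adjoint part of $p_\pm(U,D)$, cut off to a wide annulus $|\xi|\sim\mu$. Let $\widetilde P$ be a smooth projection onto a smaller annulus, equal to the identity on the spectra of $v$ and $f_2$.

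By kernel estimates, $[H_\pm,\widetilde P]=O(\|\partial U\|_{L^\infty})$ on $L^2$. On functions of frequency $\mu$,
\[ (\partial_t+iH_\mp)(\partial_t+iH_\pm)=\Box_U+O(\mu\|\partial U\|_{L^\infty}). \]
Let $\mathcal U(t,t')$ be the unitary propagator of $\partial_t+iH_+$. Then $\Box_U\widetilde P\,\mathcal U(t,t_0)\psi_0=O(\mu\|\psi_0\|_{L^2})$ in $L^1L^2$. By \eqref{hom} and Duhamel's formula,
\[ \|\widetilde P\,\mathcal U(\cdot,t_0)\psi_0\|_{L^pL^\infty}\lesssim\mu^{\sigma+\eps/5}\|\psi_0\|_{L^2}. \]
By duality and the Christ-Kiselev lemma \cite{CK}, the retarded operator with kernel $\widetilde P\,\mathcal U(t,t')\widetilde P$ maps $L^{p'}L^1$ to $L^pL^\infty$ with norm $O(\mu^{2\sigma+2\eps/5})$.

Apply these two bounds to $\psi=(\partial_t+ip_-(U,D))v$, which satisfies
\[ (\partial_t+iH_+)\psi=f_1+f_2+O_{L^2}(\|\partial U\|_{L^\infty}\|\partial v\|_{L^2}). \]
We obtain the right-hand side of \eqref{disp0} as a bound for $\|\widetilde P\psi\|_{L^pL^\infty}$. Finally, Lemma \ref{half} and the H\"older continuity of $U$ give $\|\partial v\|_{L^\infty}\lesssim\|\widetilde P\psi\|_{L^\infty}+\mu^{-2/5}\|\partial v\|_{L^\infty}$.
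\end{proof}

\begin{proof}[Proof of Proposition \ref{PB}]
Suppose that \eqref{disp0} holds at frequency $\mu$ on all subintervals of length at most $\mu^{-\eps}$. Then \eqref{disp} holds at that frequency. Indeed, we can split the time interval into $O(\mu^\eps)$ such subintervals, each carrying at most a fraction $\mu^{-\eps}$ of $\|f_1\|_{L^1L^2}$, and sum the squares. In particular, the solutions of Lemma \ref{short} are dispersive.

Let $\mu$ be large and $t_0\in[0,T]$. Apply (N4) to $U[t_0]$, with $s=s_0$ and $\Xi=\mu^3$. The regularized data are $O(1)$ in $\Hc^{s_0}$ and $O(\mu^{6\delta})$ in $\Hc^{s_1}$. We fix $\delta=\eps^2/(10C_0)$. Lemma \ref{short} then provides a solution $U^*$ on $I=[t_0,t_0+\mu^{-\eps}]\cap[0,T]$.

This solution stays in a fixed compact neighbourhood of $\mathcal K$, and satisfies the constraints by (N3). It is controlled and dispersive, with constants depending only on $M$ and $\mathcal K$. Since $\mu$ is large, Proposition \ref{PC} applies on $I$ to the pair $(U^*,U)$. Together with \eqref{Winf} at frequency $\Xi$, it gives
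\[ \sup_I\|(U-U^*)[t]\|_{1/2}\lesssim\Xi^{1/2-s_0},\qquad\|U-U^*\|_{L^\infty}\lesssim\Xi^{n/2-s_0}\le\mu^{-1}. \]
If $v$ has frequency $\mu$, then $(\Box_U-\Box_{U^*})v=O_{L^2}(\|\partial v\|_{L^2})$. So \eqref{disp0} holds for $\Box_U$ on $I$, and $U$ is dispersive. Bounded frequencies are covered by Bernstein's inequality.

Finally, apply \eqref{disp} to $v=U_\mu$ with $f_2=0$. By \eqref{w2},
\[ \|\partial U_\mu\|_{L^2L^\infty}\lesssim\mu^{\sigma+7\eps/10}\mu^{1-s_0}=\mu^{\delta+7\eps/10}. \]
Therefore $\|\B_U\|_{L^2}\lesssim\sum_\mu\mu^{\delta-3\eps/10}\lesssim1$.
\end{proof}

\section{Stability of the constant states}\label{secG}

We prove Theorem \ref{thG} by reducing it to a problem on a finite time interval, as in \cite{Ch}.

\subsection{The inversion}

After an affine change of variables that preserves the family of time slices, the metric of the constant state is Minkowski's. The data are given at $t=2$ and supported in $\{|x|\le1\}$. We raise and lower indices with the Minkowski metric, and set
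\[ y=(y^0,y')=\frac{(t,x)}{t^2-|x|^2},\qquad\rho=y_ay^a=\frac1{t^2-|x|^2},\qquad J_\alpha^a=\frac{\partial y^a}{\partial x^\alpha}=\rho\,\delta^a_\alpha-2y^ay_\alpha . \]
We use the coordinates
\[ t'=\tfrac14+\sqrt{\tfrac1{16}+|y'|^2}-y^0,\qquad x'=y'. \]
The slices $\{t'=\mathrm{const}\}$ are space-like and $\partial_{t'}$ is time-like. The region $\{t\ge2,\ |x|<t\}$ is mapped into $\{0\le t'\le1/2\}$, with $t=2$ corresponding to $t'=0$. The condition $|x|\le t-1$ becomes $y^0+|y'|\le1$, which implies $|x'|\le5/8$ when $t'\le1/2$.

In the next two subsections we show that the transformed equations have coefficients that are smooth across $\{\rho=0\}$. We then evaluate these coefficients (in the Born-Infeld case, the Lagrangian) at $\chi(x')(t',x')$ instead of $(t',x')$, where $\chi\in C_c^\infty$ equals $1$ for $|x'|\le1$. We check that the result is a null system near the zero state, in the sense of Remark \ref{remx}.

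Granting this, we apply Theorem \ref{main} finitely many times. For data that are small in $H^s$, it gives a smooth solution on $\{0\le t'\le1/2\}$, of size $O(\|u_0\|_{H^s})$ in $L^\infty$. By finite speed of propagation, this solution is supported in $\{y^0+|y'|\le1\}$, where the equations were not modified.

Transforming back and extending by zero, we obtain a global smooth solution. By \eqref{du} and \eqref{FF} below, the perturbation is $O(\rho\|u_0\|_{H^s})$. Since $\rho\le1/t$ on its support, Theorem \ref{thG} follows.

\subsection{Chaplygin gas}

Write $v=\nabla\Phi$ and $\tau^2=1+2\partial_t\Phi+|\nabla\Phi|^2$. Then $\Phi$ solves \eqref{scal} with $N=0$ and $g=(\zeta_0+v\cdot\xi)^2-\tau^2|\xi|^2$, and \eqref{null} holds. Let $u$ be the perturbation of $\Phi$. Its data can be taken compactly supported. Set $u=\rho\tilde u$. For the flat wave operator, $\Box_xu=\rho^3\Box_y\tilde u$. Since $\partial\rho/\partial x^\alpha=-2\rho y_\alpha$,
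\begin{equation}\label{du}
\partial_\alpha u=\rho\big(y_\alpha\ell_1+O(\rho)\big),\qquad\partial_\alpha\partial_\beta u=\rho\big(y_\alpha y_\beta\ell_2+O(\rho)\big),
\end{equation}
where $\ell_j$ is linear in the derivatives of $\tilde u$ of order at most $j$, with polynomial coefficients.

By \eqref{null}, the polynomial $(\partial g^{\alpha\beta}/\partial p_\gamma)\,y_\alpha y_\beta y_\gamma$, taken at the constant state, is divisible by $\rho$. The nonlinearity is thus divisible by $\rho^3$, and $\tilde u$ solves an equation \eqref{scal} with smooth coefficients. Where $\rho\ne0$, condition \eqref{null} is invariant under these changes of variables. It extends to $\rho=0$ by continuity.

\subsection{Born-Infeld system}

The system \eqref{BI} is the Euler-Lagrange system of $\mathcal L(F)=-\sqrt{-\det(\mathsf m+F)}$, for closed $2$-forms $F$. Here $\mathsf m$ is the original metric of space-time. Write $(\mathsf m+F)^{-1}=\mathsf G+\Theta$, with $\mathsf G$ symmetric and $\Theta$ antisymmetric. Then $\mathsf G$ is a nonzero multiple of the characteristic metric $g$ (see \cite{GH}).

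Expanding the determinant, the quadratic part of $\mathcal L(F+F')$ is
\begin{equation}\label{hess}
\mathcal L(F)\Big(-\tfrac14\operatorname{tr}(\mathsf GF'\mathsf GF')+\mathrm{const}\cdot\operatorname{Pf}\Theta\,\operatorname{Pf}F'\Big).
\end{equation}
Suppose that $\mathsf G(\zeta,\zeta)=\mathsf G(\zeta,e)=0$. The formulas for a perturbation of rank two give
\begin{equation}\label{rank2}
\mathrm d\mathsf G[\zeta\wedge e](\zeta,\zeta)=0,\qquad\det(\mathsf m+F+\zeta\wedge e)=\det(\mathsf m+F)\,\big(1+\Theta(e,\zeta)\big)^2 .
\end{equation}
In particular, $\mathcal L$ is affine near $F$ in the direction $\zeta\wedge e$.

Let $F_0$ be the constant state. Let $\widetilde F$ be the perturbation $F-F_0$, expressed as a $2$-form in the coordinates $y$. Then
\begin{equation}\label{FF}
F-F_0=\rho\,(y\wedge e+\rho\widetilde F),\qquad e_b=-2y^a\widetilde F_{ab},\qquad y^be_b=0 .
\end{equation}
The transformed Lagrangian and metric are
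\[ \widetilde{\mathcal L}=\rho^{-4}\big(\mathcal L(F)-\mathcal L(F_0)-\mathrm d\mathcal L(F_0)[F-F_0]\big),\qquad\widetilde{\mathsf G}^{ab}=\rho^{-2}J^a_\alpha J^b_\beta\,\mathsf G^{\alpha\beta}(F). \]

Both are smooth functions of $(y,\widetilde F)$. Indeed, the quadratic part of $\widetilde{\mathcal L}$ is smooth by the conformal invariance of \eqref{hess}. The cubic part is $\rho^{-1}$ times a polynomial that vanishes on $\{\rho=0\}$, by \eqref{rank2}. The higher order terms contain the factor $\rho^4$. In $\widetilde{\mathsf G}$, the only term that could be singular is $4\rho^{-2}y^ay^b(\mathsf G(F)-\mathsf G(F_0))(y,y)$, and it is smooth by \eqref{rank2}.

By \eqref{hess}, the Hessian of $\widetilde{\mathcal L}$ in $\widetilde F$ is a nonzero multiple of the Maxwell form of $\widetilde{\mathsf G}$, plus a multiple of the Pfaffian. This remains true after the modification of the Lagrangian for $|x'|\ge1$. The field equations therefore read
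\[ \partial_{[a}\widetilde F_{bc]}=0,\qquad\widetilde{\mathsf G}^{ab}\partial_a\widetilde F_{bc}=N_c(t',x',\widetilde F), \]
where $N$ is smooth and vanishes for $\widetilde F=0$.

Lemma \ref{fact} applies, because $\widetilde{\mathsf G}(\zeta,\zeta)F'=i_\zeta(\zeta\wedge F')+\zeta\wedge i_\zeta F'$, where $i_\zeta$ denotes contraction with $\widetilde{\mathsf G}\zeta$. For null $\zeta$, the space $K=\{\zeta\wedge e:\widetilde{\mathsf G}(\zeta,e)=0\}$ has dimension $2$, which gives (N1). Condition (N2) follows from \eqref{rank2} where $\rho\ne0$, and by continuity everywhere.

Finally, in the associated variables $(\widetilde B,\widetilde D)$ the system has the form \eqref{BI}, with a Hamiltonian that depends on $(t',x')$. Its Hessian is definite near $0$, since the slices are space-like and $\partial_{t'}$ is time-like. The system is thus symmetrizable hyperbolic and preserves the linear constraints $\nabla\cdot\widetilde B=\nabla\cdot\widetilde D=0$. Conditions (N3) and (N4) follow as in section \ref{secS}. This completes the proof of Theorem \ref{thG}. \qed

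\begin{thebibliography}{HITW}

\bibitem[AIT]{AIT} A.~Ai, M.~Ifrim, D.~Tataru, The time-like minimal surface equation in Minkowski space: low regularity solutions, \emph{Invent. Math.} 235 (2024), 745--891.

\bibitem[An]{An} P.~Anjolras, Stability of the constant states in the augmented Born-Infeld system, arXiv preprint (2023).

\bibitem[BC]{BC} H.~Bahouri, J.-Y.~Chemin, \'Equations d'ondes quasilin\'eaires et estimations de Strichartz, \emph{Amer. J. Math.} 121 (1999).

\bibitem[BCD]{BCD} H.~Bahouri, J.-Y.~Chemin, R.~Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

\bibitem[Br]{Br} Y.~Brenier, Hydrodynamic structure of the augmented Born-Infeld equations, \emph{Arch. Ration. Mech. Anal.} 172 (2004), 65--91.

\bibitem[CK]{CK} M.~Christ, A.~Kiselev, Maximal functions associated to filtrations, \emph{J. Funct. Anal.} 179 (2001).

\bibitem[Ch]{Ch} D.~Christodoulou, Global solutions of nonlinear hyperbolic equations for small initial data, \emph{Comm. Pure Appl. Math.} 39 (1986).

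\bibitem[GY]{GY} M.~Gao, H.~Yin, Global classical solutions to 3D irrotational compressible Euler equations of Chaplygin gases with weakly decaying initial data, arXiv:2608.13166.

\bibitem[GH]{GH} G.~W.~Gibbons, C.~A.~R.~Herdeiro, Born-Infeld theory and stringy causality, \emph{Phys. Rev. D} 63 (2001), 064006.

\bibitem[HITW]{HITW} J.~Hunter, M.~Ifrim, D.~Tataru, T.~K.~Wong, Long time solutions for a Burgers-Hilbert equation via a modified energy method, \emph{Proc. Amer. Math. Soc.} 143 (2015).

\bibitem[KM]{KM} S.~Klainerman, M.~Machedon, Space-time estimates for null forms and the local existence theorem, \emph{Comm. Pure Appl. Math.} 46 (1993).

\bibitem[KR]{KR} S.~Klainerman, I.~Rodnianski, Improved local well-posedness for quasilinear wave equations in dimension three, \emph{Duke Math. J.} 117 (2003).

\bibitem[KRS]{KRS} S.~Klainerman, I.~Rodnianski, J.~Szeftel, The bounded $L^2$ curvature conjecture, \emph{Invent. Math.} 202 (2015).

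\bibitem[Li]{Li} H.~Lindblad, Counterexamples to local existence for quasilinear wave equations, \emph{Math. Res. Lett.} 5 (1998).

\bibitem[MR]{MR} G.~Moschidis, I.~Rodnianski, On well-posedness for the timelike minimal surface equation, arXiv:2504.01244.

\bibitem[Oh]{Oh} G.~Ohlmann, Ill-posedness of a quasilinear wave equation in two dimensions for data in $H^{7/4}$, \emph{Pure Appl. Anal.} 5 (2023).

\bibitem[Sh]{Sh} J.~Shatah, Normal forms and quadratic nonlinear Klein-Gordon equations, \emph{Comm. Pure Appl. Math.} 38 (1985).

\bibitem[ST]{ST} H.~Smith, D.~Tataru, Sharp local well-posedness results for the nonlinear wave equation, \emph{Ann. of Math.} 162 (2005), 291--366.

\bibitem[Sp]{Sp} J.~Speck, The nonlinear stability of the trivial solution to the Maxwell-Born-Infeld system, \emph{J. Math. Phys.} 53 (2012).

\bibitem[T1]{T1} D.~Tataru, Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III, \emph{J. Amer. Math. Soc.} 15 (2002).

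\bibitem[T2]{T2} D.~Tataru, Nonlinear wave equations, \emph{Proceedings of the International Congress of Mathematicians} (Beijing, 2002), vol.~III.

\bibitem[WZ]{WZ} S.~Wang, Y.~Zhou, Global well-posedness for radial extremal hypersurface equation in $(1+3)$-dimensional Minkowski space-time in critical Sobolev space, arXiv:2212.08828.

\bibitem[ZZ]{ZZ} Z.~Zhang, Y.~Zhou, Non-time-decaying global classical solutions to nonlinear wave equations in 3D under the null condition, arXiv:2608.29500.

\bibitem[Zw]{Zw} M.~Zworski, \emph{Semiclassical Analysis}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
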